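\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Fl}{\mathit{Fl}}
\newcommand{\Cm}{\mathsf C}
\newcommand{\cG}{\mathcal G}\newcommand{\cB}{\mathcal B}\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
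\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}\newcommand{\fp}{\mathfrak p}\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}\newcommand{\fs}{\mathfrak s}\newcommand{\fo}{\mathfrak o}
\newcommand{\step}[1]{\par\medskip\emph{#1}}

\title{A Borel--Remmert theorem for homogeneous ind-varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the connected, locally projective, homogeneous ind-varieties on which the stabilizer of a point has finite-dimensional orbits. If the second Betti number is finite, such an ind-variety is, up to seminormalization, the product of an abelian variety and a flag variety of a Kac--Moody group. In general it is a direct limit of such products. No structure is imposed on the acting group: the torus, the root subgroups and the generalized Cartan matrix are all extracted from the completeness of the space. This gives an intrinsic geometric characterization of Kac--Moody flag varieties and, in particular, of affine grassmannians.
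\end{abstract}

\section*{Introduction}

One of the first questions about homogeneous spaces is which of them are projective. In finite dimension the answer is the theorem of A.~Borel and R.~Remmert \cite{BR}: a homogeneous complex projective variety is the product of an abelian variety and a flag variety of a semisimple group. For versions over other fields see \cite{Sancho}, \cite{BMS}.

In infinite dimension, two large classes of locally projective homogeneous spaces have been studied. One consists of the ind-varieties of generalized flags \cite{DP}. M.~Ignatev and I.~Penkov \cite{IP} study their automorphism groups, and raise the problem of finding further ind-groups which act on them transitively; see also \cite{FP2}. The other class consists of the flag varieties of Kac--Moody groups \cite{Mathieu}, \cite{Kumar}, among them the affine grassmannians. In both theories one starts from a group with a known root system and constructs the space from it.

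In this paper we go in the opposite direction. We start from an arbitrary connected, locally projective, homogeneous ind-variety $X=G/P$, and impose one finiteness condition: the orbits of $P$ are finite dimensional. Our main result says that $X$ is then built from an abelian variety and a Kac--Moody flag variety, just as in the theorem of Borel and Remmert. We do not assume that $X$ is smooth or has an ample line bundle, nor that $G$ contains a torus or is reductive in any sense. Every generalized Cartan matrix occurs, symmetrizable or not. Thus Kac--Moody groups, which are usually introduced by generators and relations, are forced by completeness.

The precise statement is Theorem~\ref{main} in Section~\ref{s:statement}. Sections~\ref{s:examples} and~\ref{s:background} contain examples and tools. The proof has two parts: the case of a solvable stabilizer (Section~\ref{s:solvable}) and the general case (Section~\ref{s:general}). Its starting point is a computation on a ruled surface, which shows that a curve stable under a solvable stabilizer is either fixed pointwise or an orbit of $SL(2)$. Two further difficulties are specific to infinite dimension. These copies of $SL(2)$ could a priori generate too small a group, and they could fail to satisfy the Kac--Moody relations. In Section~\ref{s:applications} we deduce a characterization of Kac--Moody flag varieties in terms of curves, and of affine grassmannians in terms of Betti numbers.

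The closest earlier results known to us are the finite-dimensional recognition theorems of \cite{OSWW} and \cite{GS}, in which a Cartan matrix is read off from given $\PP^1$-fibrations. We also adapt two classical devices: the normalizer fibration of J.~Tits \cite{Tits62} and the filtration of B.~Weisfeiler \cite{Weisfeiler}.

\section{Setting and statement of the main result}\label{s:statement}

We work over $\CC$. Varieties are reduced, but may be reducible. An \emph{ind-variety} is a direct limit $X=\varinjlim X_n$ of a sequence of closed embeddings of varieties, and the sequence is an \emph{exhaustion} of $X$. We call $X$ \emph{locally projective} if the $X_n$ are projective, and \emph{seminormal} if they can be chosen seminormal. A subset of $X$ is \emph{bounded} if it lies in some $X_n$. By a \emph{subvariety} of $X$ we always mean a bounded closed subset. We put $H_k(X)=\varinjlim H_k(X_n(\CC),\mathbb Q)$ and $b_k(X)=\dim H_k(X)$.

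An irreducible complex variety is not a countable union of proper closed subsets. Hence, for a bijective morphism $X'\to X$ of locally projective ind-varieties, each $X_n$ lies in the image of some $X'_m$. Such a morphism is therefore a homeomorphism in the Zariski and the classical topologies, and it is an isomorphism if $X$ is seminormal.

Let $G$ be an abstract subgroup of $\Aut X$, and fix $x_0\in X$. A \emph{family in $G$} over a variety $S$ is an automorphism $(s,x)\mapsto(s,g_sx)$ of $S\times X$ with $g_s\in G$ for all $s$.

\begin{definition}\label{def}
The ind-variety $X$ is a \emph{homogeneous ind-space} of $G$ if for each $n$ there are a surjective \'etale morphism $S\to X_n$ and a family $(g_s)$ in $G$ over $S$ such that $g_sx_0$ is the image of $s$.
\end{definition}

When the action comes from an ind-group or a group ind-scheme, this holds as soon as the orbit map has \'etale local sections over each $X_n$, which is the usual meaning of the formula $X=G/P$. For a direct limit of algebraic groups it is equivalent to transitivity.

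We call a subgroup $H\subset\Aut X$ \emph{pro-algebraic} if it preserves the members of some exhaustion, its image $H_n$ in $\Aut X_n$ is a closed linear algebraic subgroup for each $n$, and $H=\varprojlim H_n$.

Let $\Cm=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix. We write $\cG$ for the simply connected minimal Kac--Moody group of $\Cm$, $\cB$ for its standard Borel subgroup, and $\cP_J$ for the standard parabolic subgroup of type $J\subset I$. The flag variety $\Fl(\Cm,J)=\cG/\cP_J$ carries its standard structure of locally projective ind-variety \cite[Ch.~7]{Kumar}. The set $J$ is of \emph{finite type} if its Weyl group $W_J$ is finite.

\begin{theorem}\label{main}
Let $X$ be a connected, locally projective, homogeneous ind-space of a group $G$. Assume that all orbits of the stabilizer $P$ of $x_0$ are bounded.
\begin{itemize}
\item[\textup{a)}] If $b_2(X)<\infty$, then there exist an abelian variety $A$, a generalized Cartan matrix $\Cm$ with finite index set $I$, a subset $J\subset I$ of finite type, and a bijective morphism
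\[
\beta\colon A\times\Fl(\Cm,J)\longrightarrow X .
\]
It is an isomorphism if $\Cm$ is symmetrizable or if $X$ is seminormal. If $P$ is pro-algebraic, then $\beta$ is equivariant for a homomorphism $\cG\to G$.
\item[\textup{b)}] In general, $X$ is the direct limit of a chain $X^{(1)}\subset X^{(2)}\subset\cdots$ of homogeneous ind-spaces as in \textup{a)}. Under the morphism $\beta$ for $X^{(m)}$, each $X^{(n)}$ with $n\le m$ corresponds to $A'\times\cP_K/\cP_J$, where $A'\subset A$ is an abelian subvariety and $J\subset K\subset I$.
\end{itemize}
\end{theorem}

\begin{remark}
Symmetrizability is used only through the irreducibility of integrable highest weight modules. If $\Cm$ is not symmetrizable and $X$ is not seminormal, we do not claim that the homeomorphism $\beta$ is an isomorphism.
\end{remark}

\section{Examples}\label{s:examples}

\paragraph{2.1. The case of a projective variety.} Here the condition on orbits is empty, and Theorem~\ref{main} is the theorem of Borel and Remmert.

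\paragraph{2.2. The case of a group ind-scheme.} Let $\mathbf G$ be a group ind-scheme and $\mathbf P$ an affine subgroup scheme. Suppose that the reduced quotient $X=(\mathbf G/\mathbf P)_{\rm red}$ is connected and locally projective, and that the $\mathbf P$-torsor $\mathbf G$ is \'etale locally trivial over each $X_n$. The orbits of $\mathbf P$ are bounded because $\mathbf P$ is quasi-compact, so the theorem applies. Pairs of this kind appear in the theory of Tate group ind-schemes \cite[Section~7]{Raskin}. The model example is a loop group with a parahoric subgroup. The Kac--Moody group ind-schemes of O.~Mathieu \cite{Mathieu}, with parabolic subgroups of finite type, are also of this kind. Therefore every product $A\times\Fl(\Cm,J)$ as in a) satisfies the hypotheses of the theorem.

\paragraph{2.3. The case of generalized flags ordered by $\ZZ$.} Let $X$ be the ind-variety of generalized flags commensurable with $\{V_k\}_{k\in\ZZ}$, where all quotients $V_{k+1}/V_k$ are finite dimensional. The flags which agree with $\{V_k\}$ for $|k|\ge n$ form a $P$-stable finite-dimensional flag variety, cf.\ \cite{FP1}. These varieties form a chain as in b), and $b_2(X)=\infty$.

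\paragraph{2.4. The case of the Sato grassmannian.} Here $b_{2k}(X)$ is the number of partitions of $k$, so the Betti numbers have intermediate growth. This is impossible for a product $A\times\Fl(\Cm,J)$, as the proof of Corollary~\ref{growth} shows. Hence the condition on orbits cannot be removed from a).

\section{Further background}\label{s:background}

In this section $X$, $G$ and $P$ are as in Theorem~\ref{main}.

\paragraph{3.1. Translates.} An irreducible subvariety of $X$ is the union of its closed subsets $\{x\mid Px\subset X_m\}$, so it equals one of them. Thus $PX_n$ is bounded. From now on we take the $X_n$ to be connected and $P$-stable, and to contain $x_0$.

For a $P$-stable subvariety $Z$ and $x=gx_0$, put $Z(x)=gZ$ and $R_Z=\{(x,z)\mid z\in Z(x)\}$. Definition~\ref{def} shows that $R_Z$ is closed in $X\times X$, and that $\bigcup_{x\in D}Z(x)$ is a subvariety for every subvariety $D$. The transpose of $R_Z$ is $R_{Z^{-1}}$, where $Z^{-1}=\{g^{-1}x_0\mid gx_0\in Z\}$. This set is again a subvariety, since it is closed and lies in $P\cdot\{g_s^{-1}x_0\}$ for one family $(g_s)$.

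If $P$ is pro-algebraic, the families $g_s^{-1}g_{s'}$ on $S\times_{X_n}S$ are cocycles with values in each $P_m$. We thus obtain $G$-equivariant \emph{associated bundles} on $X$. We will use them when the fibre is a finite-dimensional $P$-module, a projective line, or a finite union of flag varieties.

\paragraph{3.2. Vector fields.} Put $\cV_n=\varinjlim_m\operatorname{Hom}(\Omega_{X_m}|_{X_n},\cO_{X_n})$. The Lie algebra of vector fields on $X$ is $\cV=\varprojlim\cV_n$. Let $\rho_n\colon\cV\to\cV_n$ be the projections. Their kernels define a topology on $\cV$. A vector field vanishing at all points is zero, because the $X_n$ are reduced.

For a $\CC$-algebra $R$ and a closed subspace $\fs\subset\cV$, we put $\fs(R)=\varprojlim(\rho_n(\fs)\otimes R)$. A family $g$ over $\Spec R$ acts on $\cV(R)$ by an $R$-linear map $\Ad g$. If $R$ is reduced and of finite type, an element of $\cV(R)$ lies in $\fs(R)$ exactly when all its values lie in $\fs$.

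If an algebraic group acts on $X$ and the exhaustion is stable, then each $\cV_n$ is a rational module. For an action of $SL(2)$ with vector fields $e,h,f$, and a closed stable subspace $\fs$, it follows that
\begin{equation}\label{sl2}
\text{if $0\ne\xi\in\cV/\fs$, $e\xi=0$ and $h\xi=k\xi$, then $k\in\ZZ_{\ge0}$ and $f^{k+1}\xi=0$.}
\end{equation}

\paragraph{3.3. Pro-algebraic groups.} A pro-algebraic group $H$ has the closed Lie algebra $\Lie H=\varprojlim\Lie H_n\subset\cV$. The pointwise stabilizer in $H$ of a subvariety is pro-algebraic, and its Lie algebra consists of the elements of $\Lie H$ which vanish on that subvariety. We call $H$ connected, solvable or unipotent if all $H_n$ are so. We say that $H$ has \emph{finite rank} if the kernel of $H\to H_n$ is unipotent for some $n$. In this case, Mostow's theorem \cite{Mostow} applied to the groups $H_n$ shows that $H$ is the semidirect product of a finite-dimensional reductive \emph{Levi subgroup} and a normal unipotent subgroup, and that any torus of $H$ lies in a Levi subgroup.

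\paragraph{3.4. Kac--Moody groups.} We use the following facts; see \cite[Chs.~5--8]{Kumar} and \cite[Chs.~4, 6, 10]{Kac}.
\begin{itemize}
\item[(K1)] The subgroups of $\cG$ containing $\cB$ are the $\cP_K$, and $\gamma\cB\gamma^{-1}\subset\cP_K$ implies $\gamma\in\cP_K$.
\item[(K2)] $\Fl(\Cm,J)$ is paved by affine spaces indexed by $W/W_J$, whose dimensions are the minimal lengths in the cosets. Their closures, the Schubert varieties, are normal and are birational images of Bott--Samelson varieties.
\item[(K3)] If $\Cm$ is symmetrizable, then $\Fl(\Cm,J)$ embeds in the projectivization of an irreducible integrable highest weight module as the orbit of the highest weight line.
\item[(K4)] An indecomposable matrix $\Cm$ which kills a vector with positive entries is \emph{affine}. Its transpose is then affine too, and all proper subsets of $I$ are of finite type. The root lattice carries a $W$-invariant positive semidefinite form with radical $\ker\Cm$, for which $(\alpha_i,\alpha_i)>0$ and $(\alpha_i,\alpha_j)\le0$ when $i\ne j$.
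\end{itemize}
If $I$ is countably infinite, $\cG$ and $\cG/\cB$ denote the direct limits over finite subsets of $I$.

\section{Proof of Theorem~\ref{main} for a solvable stabilizer}\label{s:solvable}

In this section we write $Y$, $y_0$, $B$ in place of $X$, $x_0$, $P$. We prove the following form of the theorem.

\begin{proposition}\label{solv}
Let $Y$ be a connected, locally projective, homogeneous ind-space of $G$, whose stabilizer $B$ is a connected solvable pro-algebraic group of finite rank. Then the fixed point set $N=Y^B$ equals $N_G(B)/B$ and is an increasing union of abelian varieties. There are a generalized Cartan matrix with at most countable index set, and a homomorphism $\cG\to G$ sending $\cB$ into $B$, such that
\[
\cG/\cB\times N\to Y,\qquad(\gamma\cB,n)\mapsto\gamma n,
\]
is a bijective morphism.
\end{proposition}

Write $B=T\ltimes U$ with $T$ a torus and $U$ unipotent, and put $\fb=\Lie B$, $\fu=\Lie U$. Let $\Lambda$ be the character lattice of $T$, or equivalently of $B$. For $\lambda\in\Lambda$, let $\cL_\lambda$ be the associated line bundle, so that $B$ acts by $\lambda$ on its fibre at $y_0$. The stabilizer of $y\in Y$ is denoted by $B_y$, and its Lie algebra by $\fb_y$.

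\step{Step 1. The map $y\mapsto\fb_y$.} We claim that the spaces $\rho_n(\fb_y)$, $y\in Y_n$, are the fibres of a subbundle $\cS_n$ of a trivial bundle of finite rank on $Y_n$.

Let $\fo$ be the Lie algebra of the pointwise stabilizer of $Y_n$ in $G$. For every $y\in Y_n$ it is the kernel of $\rho_n$ on $\fb_y$. Take a family $(g_s)$ as in Definition~\ref{def}, and choose $m$ such that $g_s^{-1}Y_n\subset Y_m$ for all $s$. Then $\Ad g$ induces a map $\rho_m(\fb)\otimes\cO_S\to\cV_n\otimes\cO_S$. At a point $s$ over $y$, its image is $\rho_n(\fb_y)$ and its kernel is $\rho_m(\Ad(g_s^{-1})\fo)$. Both are spanned by values of regular sections, so both dimensions are lower semicontinuous. Their sum is constant, so they are locally constant. This proves the claim. It also shows that
\begin{equation}\label{quot}
\cS_n\text{ is a quotient of the bundle associated with the $B$-module }\rho_m(\fb).
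\end{equation}

For $y\in Y_n$ we now know that $\fo$ has the same codimension in $\fb$ and in $\fb_y$. Hence
\begin{equation}\label{unimod}
\dim By=\dim\fb/(\fb\cap\fb_y)=\dim\fb_y/(\fb\cap\fb_y)=\dim B_yy_0 .
\end{equation}
For a morphism $\psi\colon\PP^1\to Y_n$ put $\kappa(\psi)=-\deg\psi^*\cS_n\ge0$. This does not depend on $n$, since the kernel of $\cS_{n+1}|_{Y_n}\to\cS_n$ is a trivial bundle. If $\kappa(\psi)=0$, then $\fb_y$, and so $B_y$, is constant along $\psi$.

\step{Step 2. The fixed points of $B$.} By \eqref{unimod}, $B$ fixes $y$ only if $B_y=B$. Thus $N=N_G(B)/B$ is a group, acting freely on $Y$ on the right by $gy_0\cdot n=gn$. By Definition~\ref{def} and \'etale descent, this action and the inversion $gy_0\mapsto g^{-1}y_0$ of $N$ are morphisms. Let $N^\circ$ be the identity component.

If $M\ni1$ is a connected subvariety of $N$, the commutator map $M\times M\to N$ contracts $\{1\}\times M$ and $M\times\{1\}$. By the rigidity lemma it is constant, so $N^\circ$ is commutative. Let now $M\ni1$ be irreducible. By commutativity, the differential of the product map $M\times\dots\times M\to N$ at any point, translated to $1$, takes values in the tangent space of $M^{-1}M$ at $1$. So the irreducible subvarieties $M\subset M^2\subset\cdots$ have bounded dimension, and they stabilize to an abelian variety. (Compare \cite{CRX} for affine ind-groups.) Hence $N^\circ$ is an increasing union of abelian varieties. In particular, $N$ and its translates contain no rational curves, and
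\begin{equation}\label{pos}
\kappa(\psi)>0\quad\text{for every nonconstant }\psi\colon\PP^1\to Y .
\end{equation}

\step{Step 3. The $B$-stable curves.} Let $\{Z_i\}_{i\in I}$ be the set of $B$-stable irreducible curves which contain $y_0$ and do not lie in $N$. Every $B$-stable irreducible curve contains a $B$-fixed point. So it either lies in $N$ or is the translate of some $Z_i$ by an element of $N_G(B)$.

\begin{lemma}\label{curve}
For each $i\in I$ the set $P_i=\{g\in G\mid gy_0\in Z_i\}$ is a subgroup.
\end{lemma}

\begin{proof}
Put $Z=Z_i$, and let $gy_0$ lie in the dense $B$-orbit $O$ of $Z$. By \eqref{unimod}, the orbit $O'=Bg^{-1}y_0$ is one-dimensional. Let $Z'$ be its closure. The normalizations $\widetilde Z$ and $\widetilde Z'$ are projective lines, since $B$ is solvable. Let $\Sigma\to\widetilde Z$ be the pullback of the associated bundle with fibre $\widetilde Z'$. It comes with a $B$-equivariant morphism $q\colon\Sigma\to Y$, which maps the fibre over $y$ onto $Z'(y)$.

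For $y\in O$, the point $y_0$ lies in the open orbit of $B_y$ on $Z'(y)$, so it has exactly one preimage in the fibre over $y$. These preimages define a $B$-stable section $\sigma_1$ of $\Sigma$ with $q(\sigma_1)=y_0$. Since $q$ is not constant, the Hodge index theorem gives $\sigma_1^2\le0$.

Choose $u\in\widetilde Z$ over $y_0$, and put $u'=\sigma_1(u)\in\widetilde Z'$. Both points lie over $y_0$, so they are fixed by $B$. The fixed point $u'$ defines a second section $\sigma_0$ of the associated bundle, and $q(\sigma_0)=Z$. The sections $\sigma_0$ and $\sigma_1$ are distinct and meet over $u$, with some multiplicity $k\ge1$.

Let $\tau,\tau'\in\Lambda$ be the weights of $T_u\widetilde Z$ and $T_{u'}\widetilde Z'$, and let $d(\lambda)$ be the degree of $\cL_\lambda$ on $\widetilde Z$. The leading term of $\sigma_1$ at $u$ is a $T$-equivariant isomorphism $(T_u\widetilde Z)^{\otimes k}\to T_{u'}\widetilde Z'$. Hence $\tau'=k\tau$. The normal bundle of $\sigma_0$ is $\cL_{\tau'}$, and $(\sigma_0-\sigma_1)^2=0$. Therefore
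\begin{equation}\label{ineq}
k\,d(\tau)=\sigma_0^2=2\,\sigma_0\cdot\sigma_1-\sigma_1^2\ \ge\ 2k-\sigma_1^2\ \ge\ 2k .
\end{equation}
In particular $\tau\ne0$, and $T$ has a second fixed point on $\widetilde Z$. Let $g_1y_0$ be its image in $Y$. The map $t\mapsto g_1^{-1}tg_1$ embeds $T$ in $B$, so its composite $\vartheta$ with the projection $B\to T$ is an automorphism of $T$. At the second fixed point, $T$ acts on $\cL_\lambda$ by $\lambda\circ\vartheta$. The weights of a line bundle at the two fixed points differ by its degree times $\tau$, so
\[
\lambda\circ\vartheta=\lambda-d(\lambda)\tau .
\]
This automorphism of the lattice $\Lambda$ has determinant $1-d(\tau)$, which must be $\pm1$. Now \eqref{ineq} forces $d(\tau)=2$ and $\sigma_1^2=0$.

It follows that $\Sigma\simeq\PP^1\times\PP^1$, and that $q$ contracts the whole ruling containing $\sigma_1$. So the curve $Z'(y)$ does not depend on $y\in Z$. It contains $q(\sigma_0)=Z$, hence $Z'=Z$ and $Z(y)=Z$ for all $y\in Z$. Thus $P_i$ is the stabilizer of $Z$.
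\end{proof}

\begin{lemma}\label{block}
Let $B\subset H\subset G$ be a subgroup such that $Z=Hy_0$ is a rational subvariety. Then $H$ is a connected pro-algebraic group of finite rank, and $Z$ is the full flag variety of a Levi subgroup $L\supset T$ of $H$.
\end{lemma}

\begin{proof}
We have $H=\{g_s\}B$ for one family $(g_s)$ over an \'etale cover of $Z$. So $H$ preserves the subvarieties $\bigcup_{y\in Z}Y_n(y)$. Its image $H_n$ in the automorphism group of such a subvariety is a constructible subgroup, hence an algebraic group. Moreover $H=\varprojlim H_n$, because $B$ is pro-algebraic. The quotient of $H_n$ by the image of $B$ is the rational projective variety $Z$. Hence $H_n$ is connected and has no abelian variety as a nontrivial quotient. So $H_n$ is linear, and the image of $B$ is a Borel subgroup. The kernel of $H\to H_n$ lies in that of $B\to B_n$, so $H$ has finite rank.
\end{proof}

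Applying this to $P_i$, we obtain a homomorphism $\varphi_i\colon SL(2)\to P_i$ whose image is normalized by $T$ and acts transitively on $Z_i\simeq\PP^1$. Let $e_i,h_i,f_i$ be the corresponding vector fields. Then $e_i\in\fu$, $h_i\in\Lie T$, and $\fp_i:=\Lie P_i=\fb\oplus\CC f_i$. Let $\alpha_i\in\Lambda$ be the weight of $e_i$, so that $T_{y_0}Z_i$ has weight $-\alpha_i$. The root $\alpha_i$ and the coroot $h_i$ are those of the reductive quotient of $P_i$. So, unlike $e_i$ and $f_i$, they do not depend on the choice of a Levi subgroup. Note that
\begin{equation}\label{up}
[\fu,\fp_i]\subset\fb .
\end{equation}

\step{Step 4. The Cartan matrix.} Put $a_{ij}=\alpha_j(h_i)$, and let $i\ne j$. We have $f_j\notin\fp_i$, since the flow of $f_j$ does not preserve $Z_i$. By \eqref{up}, the class of $f_j$ in $\cV/\fp_i$ is killed by $e_i$. So \eqref{sl2} gives $a_{ij}\le0$, and also $[f_i,f_j]\in\fp_i$ if $a_{ij}=0$. In the latter case, consider the identity
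\[
[e_j,[f_i,f_j]]=[[e_j,f_i],f_j]+a_{ji}f_i .
\]
By \eqref{up}, both double brackets lie in $\fp_j$, so $a_{ji}=0$. Thus $\Cm=(a_{ij})$ is a generalized Cartan matrix. In particular the $\alpha_i$ are pairwise distinct, and $I$ is at most countable. They may be linearly dependent. The Weyl group $W$ acts on $\Lambda$ by $s_i\mu=\mu-\mu(h_i)\alpha_i$.

For $J\subset I$, let $G_J$ be the group generated by $B$ and the $P_j$, $j\in J$. Put $F_J=G_Jy_0$ and $Q_J^+=\sum_{j\in J}\ZZ_{\ge0}\alpha_j\subset\Lambda$. Since $P_j=\varphi_j(SL(2))B$, the set $F_J$ is also an orbit of the group generated by the $\varphi_j(SL(2))$, $j\in J$. For finite $J$ it is a locally projective ind-variety, exhausted by the sets of points reached from $y_0$ by at most $k$ translates of the curves $Z_j$. The group $N_G(B)$ permutes the $P_i$, so $G'=G_IN_G(B)$ is a subgroup of $G$.

\step{Step 5. The weights of $\fb$.} Fix $J\subset I$, and define a decreasing chain of closed $T$-stable subspaces by
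\[
\fb^0=\fb,\qquad\fb^{k+1}=\{\xi\in\fb\mid[f_j,\xi]\in\fb^k\text{ for all }j\in J\},\qquad\fk_J=\bigcap\nolimits_k\fb^k .
\]
Induction on $k$, using the Jacobi identity and \eqref{up}, gives
\begin{equation}\label{filt}
[\fb,\fb^k]\subset\fb^k,\qquad[\fu,\fb^k]\subset\fb^{k+1}.
\end{equation}
So $\fk_J$ is the largest subspace of $\fb$ stable under all $\ad\fp_j$, $j\in J$. Being closed, it is stable under $G_J$. As it vanishes at $y_0$, it vanishes on $F_J$. If $\xi\in\fb\setminus\fk_J$ has weight $\mu$, then some iterated bracket $[f_{j_1},\dots[f_{j_k},\xi]\dots]$ lies in $\fp_{j_1}\setminus\fb$, and so has weight $-\alpha_{j_1}$. Hence
\begin{equation}\label{cone}
\text{the weight of any weight vector in $\fb\setminus\fk_J$ lies in $Q_J^+$.}
\end{equation}

\begin{lemma}\label{faithful}
The space $\fk=\fk_I$ is zero.
\end{lemma}

\begin{proof}
By its description above, $\fk$ is stable under $G'$. Let $y\in Y_n$, $y\neq y_0$. Choose a one-pointed stable map to $Y_n$ whose image contains $y$ and whose marked point goes to $y_0$. The coarse moduli space of stable maps of this genus and degree, with marked point going to $y_0$, is projective \cite{FuP}. So the closure of the $B$-orbit of our map contains a $B$-fixed point. We obtain a flat projective family $\cC\to\Delta$ of connected nodal curves over a smooth curve, a section $\sigma$, a point $0\in\Delta$, and a morphism $\psi\colon\cC\to Y_n$ with $\psi\circ\sigma=y_0$. The curve $\psi(\cC_0)$ is $B$-stable, and the other fibres give $B$-translates of the original map. By the beginning of Step~3, $\psi(\cC_0)\subset G'y_0$. We may assume that $0$ is the divisor of a function $t$ on $\Delta$.

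Cover $\cC$ by \'etale charts $\Spec R$, each with a family $g$ in $G$ such that $gy_0=\psi$. The rings $R$ and $R/tR$ are reduced. Fix $\xi\in\fk$ and put $\eta=\Ad(g^{-1})\xi\in\cV(R)$. We prove by induction on $k$ that, in every chart,
\begin{equation}\label{order}
\eta=\theta+t^k\zeta\quad\text{for some }\theta\in\fk(R),\ \zeta\in\cV(R).
\end{equation}
This is trivial for $k=0$. Suppose that it holds for $k$. Since $t$ is not a zero divisor, $\zeta$ is unique modulo $\fk(R)$. Let $\ell$ be a continuous linear form on $\cV$ vanishing on $\fk$. Over $\cC_0$ the family $g$ takes values in $G'$, and so preserves $\fk$. Hence the restriction of the function $\ell(\Ad(g)\zeta)$ to $t=0$ does not depend on the choice of $\zeta$. Nor does it change when $g$ is multiplied on the right by a family in $B$. These restrictions therefore glue to a regular function on $\cC_0$, which is constant.

Along the section $\sigma$, the family $g$ takes values in $B$. So there $\eta$, and hence $\zeta$, takes values in $\fk$. The constant is therefore zero. As $\ell$ is arbitrary, $\zeta$ takes values in $\fk$ over all of $\cC_0$. Thus $\zeta\in\fk(R)+t\cV(R)$, which proves \eqref{order} for $k+1$.

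We conclude that $\ell(\eta)\in\bigcap_kt^kR$ for all $\xi$ and $\ell$. By Krull's theorem, $\eta$ takes values in $\fk\subset\fb$ on every irreducible component of $\Spec R$ which meets $t=0$. So $\fk$ vanishes on the image of a neighbourhood of $\cC_0$, and hence on the image of a general fibre. Since $\fk$ is $B$-stable, it vanishes at $y$. As $y$ is arbitrary, $\fk=0$.
\end{proof}

\begin{lemma}\label{weights}
Every weight $\mu$ of $\fb$ lies in $Q_I^+$. It is $W$-conjugate either to some $\alpha_k$, or to an element $\mu'\in Q_I^+$ with $\mu'(h_i)\le0$ for all $i\in I$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{cone} and Lemma~\ref{faithful}. For the second, take $J=I$. For $0\ne\xi\in\fb$, let $d(\xi)$ be the largest $k$ with $\xi\in\fb^k$. We use induction on $d(\xi)$, where $\xi$ has weight $\mu$.

We may assume that $m=\mu(h_i)>0$ and $\mu\ne\alpha_i$ for some $i$. Let $\xi'\in\fp_i$ be the image of $\xi$ under a representative of $s_i$ in $\varphi_i(SL(2))$. Its weight $s_i\mu$ differs from $-\alpha_i$, so $\xi'\in\fb$. The vector $\xi$ belongs to the closed $\mathfrak{sl}(2)$-submodule of $\fp_i$ generated by $\xi'$. Comparing weights, we see that it lies in the closure of the span of the vectors $(\ad f_i)^a(\ad e_i)^{a+m}\xi'$, $a\ge0$. By \eqref{filt}, all of these lie in $\fb^{d(\xi')+m}$. Hence $d(\xi')<d(\xi)$, and the induction hypothesis applies to $\xi'$.
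\end{proof}

\step{Step 6. The Kac--Moody relations.} We show that the $\varphi_i$ can be chosen so that $[e_i,f_j]=0$ for all $i\ne j$. By \eqref{up}, this bracket is an element of $\fb$ of weight $\mu=\alpha_i-\alpha_j$.

Suppose that $\mu=\sum n_k\alpha_k$ with $n_k\in\ZZ_{\ge0}$. Since $\mu(h_i)>0$, we have $n_i\ge1$. Cancelling $\alpha_i$, we get a relation
\begin{equation}\label{null}
\sum n'_k\alpha_k=0,\qquad n'_k\ge0,\quad n'_j>0 .
\end{equation}
Evaluating it on all $h_l$, we see that its support is a union of connected components of the Dynkin diagram, and by (K4) these components are affine.

Assume now that $[e_i,f_j]\ne0$, for an arbitrary choice of the $\varphi$'s. By Lemma~\ref{weights} and \eqref{null}, $j$ lies in an affine component $D$. The span $\mathfrak h_D$ of the $h_l$, $l\in D$, is $W$-stable, and $\mu$ does not vanish on it because $\mu(h_j)<0$. By (K4), some combination of these $h_l$ with positive coefficients is killed by all $\alpha_k$. So an element $\mu'$ as in Lemma~\ref{weights} vanishes on $\mathfrak h_D$, and cannot be conjugate to $\mu$. Therefore $\mu\in W\alpha_k$, where necessarily $k\in D$. Since $\mu(h_i)\ne0$, also $i\in D$.

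The kernel of the map from the abstract root lattice of $D$ to $\Lambda$ lies in the radical of the form in (K4). Consequently,
\[
(\alpha_k,\alpha_k)=(\alpha_i-\alpha_j,\alpha_i-\alpha_j)\ge(\alpha_i,\alpha_i)+(\alpha_j,\alpha_j).
\]
In each affine component $D$, fix a node $p$ whose simple root has maximal length. We have shown that $[e_i,f_j]=0$ unless both $i$ and $j$ lie in one of the sets $J=D\setminus\{p\}$.

Such a set $J$ is of finite type, so it supports no relation \eqref{null}. By \eqref{cone}, for distinct $i,j\in J$ the bracket $[e_i,f_j]$ lies in $\fk_J$, and so vanishes on $F_J$. Lemma~A of the Appendix, applied to the ind-variety $F_J$, shows that $F_J$ is a bijective image of a finite-dimensional flag variety. By Lemma~\ref{block}, $F_J$ is the full flag variety of a Levi subgroup $L\supset T$ of $G_J$. The $B$-stable curves $Z_j$, $j\in J$, correspond to distinct simple roots of $L$. We replace each $\varphi_j$, $j\in J$, by the corresponding simple root homomorphism of $L$. The relations within $J$ then hold. The remaining relations continue to hold, since they were proved for an arbitrary choice.

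Now Lemma~A applies to $Y$ and to every finite subset of $I$. It gives a homomorphism $\cG\to G$ sending $\cB$ into $B$, and a bijective morphism from $\cG/\cB$ onto $F_I$. By (K1), $\cB$ has only one fixed point on $\cG/\cB$. So $F_I\cap N=\{y_0\}$, that is, $G_I\cap N_G(B)=B$. Hence the morphism $\cG/\cB\times N\to Y$ is injective, with image $G'y_0$.

\step{Step 7. Surjectivity.} The translates of $F_I$ form a partition of $Y$; we call them \emph{leaves}. We show by induction on $\kappa(\psi)$ that the image of every morphism $\psi\colon\PP^1\to Y$ lies in a leaf.

Let $\psi$ be nonconstant. By \eqref{quot} and Lemma~\ref{weights}, $\psi^*\cS_n$ is a quotient of an iterated extension of line bundles $\psi^*\cL_\mu$ with $\mu\in Q_I^+$. By \eqref{pos}, its degree is negative. So these line bundles cannot all have nonnegative degree, and $\deg\psi^*\cL_{-\alpha_i}>0$ for some $i$.

Let $\Sigma\to\PP^1$ be the pullback of the associated bundle with fibre $Z_i$, and let $q\colon\Sigma\to Y$ be the natural morphism. The section $\sigma_0$ defined by $y_0$ satisfies $q\circ\sigma_0=\psi$ and $\sigma_0^2=\deg\psi^*\cL_{-\alpha_i}>0$. The surface $\Sigma$ also has a section $\sigma_1$ with $\sigma_1^2\le0$, and $\sigma_0-\sigma_1$ is equivalent to a positive multiple of a fibre. Applying \eqref{pos} to the fibre, we get $\kappa(q\circ\sigma_1)<\kappa(\psi)$. By induction, $q(\sigma_1)$ lies in a leaf. The image of each fibre lies in a leaf and meets $q(\sigma_1)$, so all of $q(\Sigma)$ lies in one leaf.

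For any $y\in Y$, the closure of $By$ is a rational projective variety containing a point of $N$. So $y$ is joined to $N$ by a chain of rational curves, and $y\in N_G(B)F_I=G'y_0$. The morphism $\cG/\cB\times N\to Y$ is thus bijective, hence a homeomorphism. Since $Y$ is connected, $N=N^\circ$. This completes the proof of Proposition~\ref{solv}.\qed

\begin{remark}\label{normal}
The divisible group $N$ acts trivially on the lattice $\Lambda$, because $GL(\Lambda)$ is residually finite. Since the $\alpha_i$ are distinct, $N_G(B)$ normalizes each $P_i$.
\end{remark}

\section{Proof of Theorem~\ref{main} in the general case}\label{s:general}

Let $X^{(n)}$ be the class of $x_0$ for the equivalence relation generated by $R_{X_n}$. Equivalently, it is the orbit of the subgroup generated by $\{g\in G\mid gx_0\in X_n\}$. By Section~3.1, the points reached from $x_0$ in at most $k$ steps form a subvariety. These subvarieties make $X^{(n)}$ a connected homogeneous ind-space satisfying the hypotheses of the theorem. Since $X_n\subset X^{(n)}$, we have $X=\varinjlim X^{(n)}$.

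We call $X$ \emph{finitely generated} if $X=X^{(n)}$ for some $n$. Each $X^{(n)}$ is finitely generated. In Steps~1--4 we prove the following.

\begin{proposition}\label{fg}
If $X$ is finitely generated, then all conclusions of Theorem~\ref{main}~\textup{a)} hold.
\end{proposition}

\step{Step 1. Reduction to a pro-algebraic stabilizer.} Let $G^0$ be generated by the elements $g_sg_{s'}^{-1}$, where $(g_s)$ is a family as in Definition~\ref{def} and $s,s'$ lie in the same connected component of its base. This group acts trivially on $H_2(X)$. Its orbits are open, so it is transitive. Replacing $g_s$ by $g_sg_{s'}^{-1}h$, where $h\in G^0$ and $hx_0=g_{s'}x_0$, we see that $X$ is a homogeneous ind-space of $G^0$.

Let $\overline G\supset G^0$ be the group of all automorphisms of $X$ which act trivially on $H_2(X)$ and preserve all relations $R_Z$. The stabilizer of $x_0$ in $\overline G$ is $\varprojlim Q_n$, where $Q_n\subset\Aut X_n$ is the closed subgroup preserving $x_0$, the sets $R_Z\cap(X_n\times X_n)$, and the map $H_2(X_n)\to H_2(X)$.

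For large $m$, this last map has the same kernel as $H_2(X_n)\to H_2(X_m)$. So $Q_n$ preserves the restriction of an ample class of $X_m$, and is of finite type. An anti-affine subgroup of $Q_n$ acts trivially on all infinitesimal neighbourhoods of each of its fixed points. Its fixed locus is therefore open, closed and nonempty, and the subgroup is trivial. Hence $Q_n$ is linear. The images of the $Q_m$ in $Q_n$ stabilize, so $\varprojlim Q_n$ is pro-algebraic.

If $P$ is not pro-algebraic, we replace $G$ by $\overline G$. The relations $R_Z$ are not affected by this, nor by passing to a transitive subgroup.

\step{Step 2. The stabilizer has finite rank.} Let $X=X^{(n)}$, and choose $m$ with $X_n\cup X_n^{-1}\subset X_m$. Then each point of $X$ is the end of a chain $x_0,x_1,\dots,x_r$ with $x_{k+1}\in X_m(x_k)$. Let $h$ be a semisimple element of the kernel of $P\to P_m$.

Suppose that $h$ fixes $X_m(x)$ pointwise. For $z=gx_0\in X_m(x)$, the element $g^{-1}hg$ lies in $P$, and its image in $P_m$ is semisimple. The characteristic polynomial of this image in a faithful representation of $P_m$ is a regular function of $z$. It is constant, because $X_m(x)$ is connected and projective. At $z=x$ the image is trivial, so it is trivial for all $z$. Thus $h$ fixes $X_m(z)$ pointwise.

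Moving along chains, we get $h=1$. By the Jordan decomposition, the kernel of $P\to P_m$ is unipotent.

\step{Step 3. Construction of $\beta$.} Let $B\subset P$ be the preimage of a Borel subgroup of $P_m$. It is connected, solvable and of finite rank. Consider the associated bundle over $X$ with fibre $P/B$. It is a flag bundle over a finite \'etale cover of $X$, so it is locally projective. Let $Y$ be the connected component of its base point $y_0$, and let $\pi\colon Y\to X$ be the projection. We replace $G$ by the stabilizer of $Y$, which is still transitive on $X$. Multiplying the families $g_s$ by local sections of $L\to P/B$, where $L$ is a Levi subgroup of $P$, we see that $Y$ is a homogeneous ind-space of $G$ with stabilizer $B$. So Proposition~\ref{solv} applies, and we use the notation of its proof.

The subvariety $\pi^{-1}(X_n)$ lies in $F_K\cdot A'$ for some finite $K\subset I$ and some abelian subvariety $A'\subset N$. By Remark~\ref{normal}, the elements $g$ with $gy_0\in F_K\cdot A'$ form a subgroup. It contains all $g$ with $gx_0\in X_n$, so it equals $G$. Hence $I=K$ is finite and $N=A'$ is an abelian variety.

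The identity component $P^\circ$ is generated by $B$ and its minimal parabolic subgroups. So $P^\circ=G_J$ for some $J\subset I$, and $J$ is of finite type because $F_J=P^\circ/B$ is finite dimensional. We have $P=P^\circ N_P(B)$, and $\Gamma=N_P(B)/B$ is a finite subgroup of $N$. By Remark~\ref{normal}, the fibre of $\pi$ through $\gamma n$, where $\gamma\in\cG$ and $n\in N$, is $\gamma F_J\cdot n\Gamma$.

Put $A=N/\Gamma$. The morphism $N\times\cG/\cB\to X$ has the same fibres as the smooth surjection $N\times\cG/\cB\to A\times\Fl(\Cm,J)$. It therefore descends to a bijective morphism $\beta$. The action of $N$ on $Y$ descends to an action of $A$ on $X$, and $\beta$ is equivariant for $A\times\cG$. As noted in Section~\ref{s:statement}, $\beta$ is an isomorphism if $X$ is seminormal.

\step{Step 4. The symmetrizable case.} It suffices to show that $\beta$ is injective on tangent spaces, for then it is a closed embedding on each member of an exhaustion. By equivariance, we only need to check the base point. By (K3), the tangent space there lies in $\Lie A\oplus\operatorname{Hom}(\CC v,V/\CC v)$, where $V$ is an irreducible module with highest weight vector $v$.

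The kernel of $d\beta$ is $\cB$-stable. If it is nonzero, it contains a nonzero vector killed by all $e_i$. Since $V$ is irreducible, the vectors in $V/\CC v$ killed by all $e_i$ are spanned by the $f_iv$, $i\notin J$. The torus of $\cG$ acts on the corresponding tangent vectors by the distinct nonzero weights $-\alpha_i$, and it acts trivially on $\Lie A$. So the kernel contains a nonzero vector tangent either to $A$ or to the orbit of one of the groups $\varphi_i(SL(2))$. This is impossible: in characteristic zero, an injective equivariant morphism from an orbit of an algebraic group is an immersion. Proposition~\ref{fg} is proved.

\step{Step 5. The inclusions $X^{(n)}\subset X^{(m)}$.} Apply Steps~1--3 to $X^{(m)}$, and keep their notation. Since $X^{(n)}$ is a class of a $G$-invariant equivalence relation, $H=\{g\in G\mid gx_0\in X^{(n)}\}$ is a subgroup containing $P$. By (K1), its preimage in $\cG$ is $\cP_K$ for some $K\supset J$.

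Write $g\in H$ as $\gamma\nu$, with $\gamma$ coming from $\cG$ and $\nu\in N_G(B)$. Then $\gamma B\gamma^{-1}=gBg^{-1}\subset H$. By (K1) we get $\gamma\in\cP_K$, and so $\nu\in H$. Hence $\beta^{-1}(X^{(n)})=A'\times\cP_K/\cP_J$ for a subgroup $A'\subset A$. This subgroup is an increasing union of connected subvarieties, so it is an abelian subvariety. This proves b).

By (K2), $H_2(A'\times\cP_K/\cP_J)=H_2(A')\oplus\mathbb Q^{K\setminus J}$. So the map $H_2(X^{(n)})\to H_2(X^{(m)})$ is injective, and it is bijective only if $X^{(n)}=X^{(m)}$. If $b_2(X)<\infty$, the chain $X^{(n)}$ must stabilize. Then $X$ is finitely generated, and a) follows from Proposition~\ref{fg}.\qed

\section{Two applications}\label{s:applications}

The condition on the stabilizer can be replaced by a condition on curves.

\begin{corollary}
Let $X$ be a locally projective homogeneous ind-space, with a line bundle which is ample on each $X_n$. Suppose that, for some $d$, any two points of $X$ are joined by a chain of irreducible curves of degree at most $d$, and that the union of all such curves through $x_0$ is bounded. Then there is a bijective morphism $A\times\Fl(\Cm,J)\to X$ as in Theorem~\ref{main}~\textup{a)}.
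\end{corollary}

\begin{proof}
Replace $G$ by the group $G^0$ from Step~1 of Section~\ref{s:general}. Its construction does not use the condition on orbits, and it preserves degrees of curves. The closure $Z$ of the union in the statement is then a $P$-stable subvariety. The ends of the chains $x_0,\dots,x_r$ with $x_{k+1}\in Z(x_k)$ form a $P$-stable subvariety for each $r$, and these subvarieties cover $X$. So the orbits of $P$ are bounded and $X$ is finitely generated. Now apply Proposition~\ref{fg}.
\end{proof}

In particular, a homogeneous ind-subvariety of $\PP^\infty$ which is connected by chains of lines, and in which the lines through a point sweep out a bounded set, is a bijective image of a Kac--Moody flag variety.

For an affine matrix $\Cm$, the ind-varieties $\Fl(\Cm,J)$ with $J\ne I$ are the partial affine flag varieties of possibly twisted loop groups. We call them \emph{affine grassmannians} when $|I\setminus J|=1$, and we call $|I|-1$ their \emph{rank}.

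\begin{corollary}\label{growth}
Let $X$ be as in Theorem~\ref{main}~\textup{a)}, and suppose that its Betti numbers grow subexponentially. Then they grow at most polynomially, and $X$ is isomorphic to a product of an abelian variety, a finite-dimensional flag variety, partial affine flag varieties, and flag varieties of $2\times2$ generalized Cartan matrices. Such an $X$ is an affine grassmannian of rank at least two if and only if $b_2(X)=1$ and its Betti numbers are unbounded.
\end{corollary}

\begin{proof}
Since $W_J$ is finite, (K2) shows that the sums $\sum_{k\le r}b_k(X)$ have the same type of growth as $W$. A Coxeter group has polynomial growth if all its irreducible factors are finite or affine, and exponential growth otherwise \cite{Harpe}. An indecomposable generalized Cartan matrix whose Weyl group is finite or affine is of finite type, of affine type, or of size two. All such matrices are symmetrizable, so $\beta$ is an isomorphism, and $\Fl(\Cm,J)$ is the product of the flag varieties of the components. If $b_2(X)=1$, exactly one factor is not a point. Its Betti numbers are unbounded exactly when it is of affine type and has rank at least two.
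\end{proof}

\section*{Appendix: from vector fields to actions of Kac--Moody groups}

The following is a version, for actions on ind-varieties, of the standard integration of integrable representations.

\begin{lemmaA}
Let $\Cm=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix with $I$ finite. Let $\varphi_i$, $i\in I$, be algebraic actions of $SL(2)$ on a locally projective ind-variety $Y$, whose vector fields satisfy
\[
[h_i,h_j]=0,\quad[h_i,e_j]=a_{ij}e_j,\quad[h_i,f_j]=-a_{ij}f_j,\quad[e_i,f_j]=\delta_{ij}h_i .
\]
Then the $\varphi_i$ extend to a homomorphism $\cG\to\Aut Y$. If all $e_i$ and $h_i$ vanish at a point $y_0$, and no $f_i$ does, then the orbit map of $y_0$ induces an injective morphism $\cG/\cB\to Y$.
\end{lemmaA}

\begin{proof}
The Serre relations follow from \eqref{sl2} and its analogue for lowest weight vectors. So the Lie algebra $\mathfrak g$ defined by the Chevalley--Serre relations maps to $\cV$. Each $\mathfrak{sl}(2)$ acts locally finitely on $\mathfrak g$, and $\cV$ is an inverse limit of rational modules for each $\varphi_i$. Hence the map $\mathfrak g\to\cV$ is equivariant for each copy of $SL(2)$. In particular, the image of a real root vector is conjugate to a multiple of some $e_i$. It is therefore the vector field of a unique action of $\mathbb G_a$.

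By \cite{Tits87}, $\cG$ is generated by its torus and its real root subgroups, subject to relations of three kinds:
\begin{itemize}
\item relations inside each copy of $SL(2)$;
\item formulas for conjugating the torus and the root subgroups by elements of the torus and by representatives of the simple reflections;
\item commutator formulas for prenilpotent pairs of roots, which hold in the unipotent groups of certain finite-dimensional nilpotent subalgebras of $\mathfrak g$.
\end{itemize}
Relations of the first kind hold in $\Aut Y$ by assumption. Those of the second kind follow from the equivariance above, because an action of a connected algebraic group is determined by its vector fields. The two sides of a relation of the third kind are families of automorphisms over $\mathbb A^2$. By the Campbell--Hausdorff formula they agree over every infinitesimal neighbourhood of the origin, so they coincide. This gives the homomorphism.

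The positive root vectors lie in the Lie algebra generated by the $e_i$, so they vanish at $y_0$. The stabilizer of $y_0$ thus contains $\cB$ but no $\cP_{\{i\}}$, and by (K1) it equals $\cB$. Finally, take a reduced word $s_{i_1}\cdots s_{i_k}$. The morphism
\[
SL(2)^k\to Y,\qquad(g_1,\dots,g_k)\mapsto\varphi_{i_1}(g_1)\cdots\varphi_{i_k}(g_k)y_0,
\]
factors set-theoretically through the corresponding Schubert variety. It descends to the Bott--Samelson variety, onto which $SL(2)^k$ maps with local sections. It then descends to the Schubert variety, which is normal by (K2).
\end{proof}

\end{document}
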